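\documentclass[a4paper,12pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{coroll}{Corollary}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\hh}{\hat h}

\title{Preperiodic points for general families of endomorphisms of projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
Let $V$ be an $n$-dimensional algebraic family of $N$-tuples of forms of degree $d\geq 2n+4$ on $\PP^N$, and let $F$ be a general $N$-tuple. We consider the endomorphisms $[f_0:F+G]$ of $\PP^N$, with $G\in V$ and $f_0$ arbitrary. We prove that such a map, over any number field, has at most $C^s$ rational preperiodic points, where $s$ counts the archimedean places and the places of bad reduction and $C$ depends only on $V$ and $F$. For the same maps we prove the dynamical Lang conjecture with a constant depending only on $V$, $F$ and $s$.
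\end{abstract}

\section*{Introduction}
Let $f\colon\PP^N\to\PP^N$ be a morphism of degree $d\geq2$ over a number field $K$. The \emph{orbit} of a point $P$ is the set $O_f(P)=\{P,f(P),f^2(P),\ldots\}$, and $P$ is \emph{preperiodic} when this set is finite. We write $h$ for the absolute logarithmic height, $h^+=\max\{1,h\}$, and $h(f)$ for the height of the point of projective space given by the coefficients of $f$. The preperiodic points are the zeros of the \emph{canonical height} $\hh_f(P)=\lim d^{-i}h(f^i(P))$.

Morton and Silverman \cite{MS1} conjectured that the number of preperiodic points in $\PP^N(K)$ is bounded in terms of $N$, $d$ and $[K:\QQ]$. Silverman's dynamical Lang conjecture \cite[Conjecture 16.3]{Survey} asserts that, if $P\in\PP^N(K)$ has Zariski dense orbit, then $\hh_f(P)$ grows at least linearly with the height of $f$ in moduli space. Each conjecture has a weak form, in which the constants may also depend on the number $s$ of places that are archimedean or of bad reduction for $f$.

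For $N=1$ the weak forms are theorems. Benedetto \cite{Ben} showed that a polynomial has $O(s\log s)$ rational preperiodic points, and bounds for rational functions were obtained from $S$-unit equations (see \cite{CP,Tro}). Lower bounds for the canonical height were given by Ingram \cite{Ing} for $z^d+c$ and by Looper \cite{Lo1} for polynomials. Recently Yap \cite{Yap} proved, for all rational functions, that
\[
\#\Big\{P\in\PP^1(K)\ \Big|\ \hh_f(P)\leq \frac{c_1}{s}\,h_{\mathcal M}(f)\Big\}\leq c_2\,s\log s ,
\]
where $h_{\mathcal M}$ is a height on moduli space and $c_1,c_2$ depend only on $d$. For $z^d+c$ with $d\geq4$, R.~Zhang \cite{Zh} has bounded the number of preperiodic points in terms of $K$ and $d$ alone.

For $N\geq2$ both weak forms are open. Reduction modulo a good prime still bounds the periods (see Hutz \cite{Hu}), but not the number of steps that a point takes to reach its cycle. Bell, Ghioca and Tucker \cite{BGT} bound whole orbits for \'etale maps, which excludes the maps considered here. Levy, Manes and Thompson \cite{LMT} treat the twists of a single map. Looper \cite{Lo2} has extended to all dimensions the Green's function estimates used when $N=1$, with constants depending on the map. Over number fields, we know of no earlier proof of the weak forms for a family with many moduli, apart from families, such as products, that reduce to dimension one.

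We shall prove both weak forms, in every dimension, for a general translate of an arbitrary family whose dimension is not too large compared with $d$. Let $\FF$ be the affine space of forms of degree $d$ in $X_0,\ldots,X_N$. We say that $f=[f_0:\cdots:f_N]$ has \emph{good reduction} at a finite place $v$ if, once the $f_i$ are scaled together so that their coefficients are $v$-integral and one of them is a unit, their reductions have no common zero in $\PP^N$ over the algebraic closure of the residue field. Given a subvariety $V\subset\FF^N$ and a point $F\in\FF^N(\Qb)$, we say that $f$ is \emph{of type $(V,F)$} over $K$ if it is given by forms $f_i\in\FF(K)$ without common zeros such that
\[
(f_1,\ldots,f_N)\in F+V(\Qb).
\]
Nothing else is required of $f_0$, so that all of its $\binom{N+d}{N}$ coefficients are free parameters.

\begin{theorem}\label{T1}
Let $N\geq1$, let $V\subset\FF^N$ be an irreducible closed subvariety of dimension $n$ over $\Qb$, and suppose that $d\geq2n+4$. There is a dense Zariski open set $U\subset\FF^N$ such that for each $F\in U(\Qb)$ the following holds with a constant $C=C(V,F)$.

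Let $K$ be any number field, $S$ a set of $s$ places of $K$ which includes the archimedean ones, and $f$ an endomorphism of $\PP^N$ of type $(V,F)$ over $K$ with good reduction outside $S$. Then $f$ has at most $C^s$ preperiodic points in $\PP^N(K)$.
\end{theorem}

\begin{theorem}\label{T2}
The constant $C$ of Theorem \ref{T1} can be chosen so that, for all $K$, $S$ and $f$ as there, every $P\in\PP^N(K)$ with Zariski dense orbit satisfies
\[
\hh_f(P)\geq d^{-C^s}h^+(f),
\]
and every $P\in\PP^N(K)$ with infinite orbit satisfies $\hh_f(P)\geq d^{-C^s}$.
\end{theorem}

Since $h_{\mathcal M}(f)\ll h^+(f)$, the first inequality is the dynamical Lang inequality for these maps. We do not obtain the weak conjectures for all endomorphisms of $\PP^N$ at once: $F$ has to be general, and our constant $C$, which we have not computed, depends on it.

The main step in the proofs is a \L ojasiewicz inequality that is uniform in the place and in $G\in V$, however large $G$ may be. It says that the set where $F+G$ is smaller than $\varepsilon$ is covered by a bounded number of balls of radius about $\varepsilon^{1/(n+1)}$. We obtain it by counting transcendence degrees in a valued field, as in the usual proof of Abhyankar's inequality. That field is an ultraproduct; limits along ultrafilters are also the source of uniformity in \cite{Yap}. We then apply the gap principle and Mahler's device of sorting approximations by their distribution over $S$, as is done for $S$-unit equations (see \cite{Ev}). This shows that in each range of heights there are few points at which $f$ fails to increase the height substantially. Finally, interpolation along orbits shows that only boundedly many ranges matter.

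Taking $f_0=X_0^d$ we obtain polynomial maps.

\begin{coroll}\label{C1}
Let $V$ be an irreducible $n$-dimensional variety of polynomial maps $\mathbb{A}^N\to\mathbb{A}^N$ of degree less than $d$, where $d\geq2n+4$. Let $F$ be a polynomial map of degree $d$ over $\Qb$ lying outside a certain proper Zariski closed set. There is a constant $C=C(V,F)$ with the following property. If $K$ is a number field over which $F$ is defined, $S$ is as in Theorem \ref{T1}, and $G\in V$ has $S$-integral coefficients in $K$, then $F+G$ has at most $C^s$ preperiodic points in $K^N$ and satisfies the inequalities of Theorem \ref{T2}.
\end{coroll}

For example, the corollary applies to all the translates $F+c$, with $c$ an $S$-integral vector, when $d\geq2N+4$. It applies to all $S$-integral perturbations of $F$ of degree at most $e$ when $d\geq2N\binom{N+e}{N}+4$.

\section{Proofs}
We fix $N$, $d$ and $V$ as in Theorem \ref{T1}, and we use these symbols throughout:
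\begin{itemize}
\item[$\mu$] the integer $n+1$, so that $d\geq2\mu+2$;
\item[$r$] the dimension of $\FF^{N+1}$;
\item[$|\cdot|_v$] an absolute value on $K$, or on $\Qb$, extending the usual or a $p$-adic absolute value of $\QQ$;
\item[$\omega_v$] the weight $[K_v:\QQ_v]/[K:\QQ]$ of a place $v$ of $K$.
\end{itemize}
The absolute value of a vector, or of a tuple of polynomials, is the maximum of the absolute values of its coordinates, or coefficients. Thus $h([x])=\sum_v\omega_v\log|x|_v$.

A \emph{system of constants} is a family of real numbers $c_p\geq1$, indexed by the places of $\QQ$ and almost all equal to $1$. We put $c_v=c_p$ when $v$ lies above $p$. Then $\sum_v\omega_v\log c_v=\sum_p\log c_p$ for every $K$. By the triangle inequality, for each polynomial $\Theta(x,w)$ over $\Qb$, in two groups of variables, with $\Theta(x,0)=0$, there is a system of constants such that
\begin{equation}\label{triangle}
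|\Theta(x,w)|_v\leq c_v|w|_v\qquad\text{whenever } |x|_v\leq1,\ |w|_v\leq1 .
\end{equation}

For $P=[x]$ and $Q=[y]$ in $\PP^N$ we use the logarithmic distance (compare \cite{MS2})
\[
\delta_v(P,Q)=-\log\frac{|x\wedge y|_v}{|x|_v|y|_v},\qquad x\wedge y=(x_iy_j-x_jy_i)_{i<j}.
\]
It is non-negative at the finite places and at least $-\log2$ at the others. For distinct $P,Q\in\PP^N(K)$ the sum of $\omega_v\delta_v(P,Q)$ over all places is $h(P)+h(Q)-h([x\wedge y])$. Therefore
\begin{equation}\label{liouville}
\sum_{v\in S}\omega_v\delta_v(P,Q)\leq h(P)+h(Q)
\end{equation}
for every set $S$ that includes the archimedean places. We measure how small a tuple $g\in\FF^N$ is at $P=[x]$ by
\[
\lambda_v(g,P)=\max\Big\{0,\,-\log\frac{|g(x)|_v}{|x|_v^d}\Big\}\in[0,\infty].
\]

We shall use two known results. Valuations are allowed to have any rank and are written multiplicatively.

\medskip
\noindent{\bf Theorem A} (Chevalley, see \cite[Theorem 10.2]{Mat}). \emph{If $R$ is a subring of a field $L$ and $I$ is a proper ideal of $R$, then there is a valuation on $L$ with $|R|\leq1$ and $|I|<1$.}

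\medskip
\noindent{\bf Theorem B} (\cite[Theorem 3.1]{CS}, see also \cite{KS}). \emph{There is a constant $C_1=C_1(N,d)\geq1$ such that}
\[
|\hh_\varphi(P)-h^+(P)|\leq C_1h^+(\varphi)
\]
\emph{for every endomorphism $\varphi$ of $\PP^N$ of degree $d$ over $\Qb$ and every $P\in\PP^N(\Qb)$.}

\medskip
The following proposition provides the open set $U$.

\begin{prop}\label{local}
There are a dense open set $U\subset\FF^N$ and an integer $M$ such that, for each $F\in U(\Qb)$, some system of constants has the following properties for all $g\in F+V(\Qb)$ and all $v$.
\begin{description}
\item{(a)} $|g|_v\geq 1/c_v$.
\item{(b)} For every real $\lambda\geq0$, the set $\{P\in\PP^N(\Qb)\mid\lambda_v(g,P)\geq\lambda\}$ can be divided into at most $M$ parts so that
\[
\delta_v(P,Q)\geq\frac{\lambda}{\mu}-\log c_v
\]
for any two points $P,Q$ in the same part.
\end{description}
\end{prop}

Its proof rests on three lemmas. We call two non-zero elements $y,z$ of a valued field \emph{equivalent} if $|y-z|<|y|$. This is an equivalence relation, compatible with products, and equivalent elements have the same absolute value.

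\begin{lemma}\label{classes}
Every set $Y$ of $m\geq1$ elements of a valued field contains an element $t_0$ such that the differences $t-t_0$, for $t\in Y\setminus\{t_0\}$, represent at least $\log_2m$ equivalence classes.
\end{lemma}
\begin{proof}
We use induction on $m$, the case $m=1$ being trivial. Let $\rho$ be the largest distance between elements of $Y$. The relation $|t-t'|<\rho$ divides $Y$ into $b\geq2$ parts. Choose $t_0$ by applying the inductive hypothesis to the largest part. This gives at least $\log_2(m/b)$ classes, all of absolute value less than $\rho$. Taking one element $t$ from each remaining part gives $b-1$ pairwise inequivalent differences of absolute value $\rho$. Since $b-1\geq\log_2b$, the lemma follows.
\end{proof}

Let $L\supset\Qb$ be a valued field whose valuation is trivial on $\Qb$. We call a tuple $y=(y_1,\ldots,y_k)$ of non-zero elements of $L$ \emph{free} if
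\[
\Big|\sum_\nu \gamma_\nu y^\nu\Big|=\max_{\gamma_\nu\neq0}|y^\nu|
\]
for every non-zero polynomial $\sum_\nu\gamma_\nu Y^\nu$ over $\Qb$. The entries of a free tuple are algebraically independent over $\Qb$.

\begin{lemma}\label{free}
Let $y$ be a free tuple. It stays free when its entries are replaced by equivalent elements. Moreover, the elements $z\in L^*$ for which $(y,z)$ is not free lie in countably many equivalence classes.
\end{lemma}
\begin{proof}
Such a replacement changes each monomial $y^\nu$ by an element of absolute value less than $|y^\nu|$. This proves the first assertion.

For the second, extend the valuation to an algebraic closure of $L$. Let $\Phi(Y,Z)=\sum_j\Phi_j(Y)Z^j$ be a non-zero polynomial over $\Qb$, and factor $\Phi(y,Z)=\alpha\prod_i(Z-\zeta_i)$. Since $y$ is free, the largest absolute value of a monomial of $\Phi$ at $(y,z)$ is $\max_j|\Phi_j(y)z^j|$. By Gauss's lemma this equals $|\alpha|\prod_i\max\{|z|,|\zeta_i|\}$. The last product is $|\Phi(y,z)|$, unless $z$ is equivalent to one of the $\zeta_i$. Thus each $\Phi$ excludes finitely many classes, and there are countably many $\Phi$.
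\end{proof}

In the next lemma we set $X_0=1$, so that the elements of $\FF^N$ become polynomial maps $\mathbb{A}^N\to\mathbb{A}^N$ of degree at most $d$. We write $t(x)$ for the first coordinate of $x\in\mathbb{A}^N$.

\begin{lemma}\label{valuation}
There is an integer $m\geq2$ for which the following data do not exist:
\begin{description}
\item{(1)} a valued field $L\supset\Qb$ and a point $F\in\FF^N(L)$, with coefficients algebraically independent over $\Qb$, such that the valuation is trivial on $\Qb(F)$;
\item{(2)} a point $G\in V(L)$;
\item{(3)} a set $X\subset L^N$ of $m$ points such that, for all $x,x',x''\in X$ with $x'\neq x''$,
\begin{equation}\label{small}
|x|\leq1\qquad\text{and}\qquad|(F+G)(x)|<|t(x')-t(x'')|^{\mu}.
\end{equation}
\end{description}
\end{lemma}
\begin{proof}
Suppose that they exist for every $m$. By (\ref{small}), $t$ is injective on each $X$, and we choose a base point in $X$ by applying Lemma \ref{classes} to $t(X)$. Now take the ultraproduct of these data along a non-principal ultrafilter. We obtain $L$, $F$ and $G$ satisfying (1) and (2), a set $X\subset L^N$ satisfying (\ref{small}), and a base point $x^{(0)}\in X$. A non-principal ultraproduct of a sequence of finite sets whose sizes tend to infinity is uncountable. Hence the differences $t(x)-t(x^{(0)})$, for $x\in X\setminus\{x^{(0)}\}$, represent uncountably many classes.

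Let $a=\dim\FF^N$. By (1), the $a$ coefficients of $F$ form a free tuple. Applying Lemma \ref{free} $\mu$ times, we find $x^{(1)},\ldots,x^{(\mu)}\in X$ such that, with $t_j=t(x^{(j)})$, the tuple
\begin{equation}\label{tuple}
(\text{the coefficients of }F,\ t_1-t_0,\ \ldots,\ t_\mu-t_0)
\end{equation}
is free. In particular the $t_j$ are distinct.

Since $\mu\leq d$, we can write $F(x)=F'(x)+u(t(x))$, where $u$ consists of the terms of $F$ in the monomials $1,t,\ldots,t^\mu$. Thus $u$ accounts for $N(\mu+1)$ of the coefficients of $F$, and $F'$ for the others. Let $E\subset L$ be the field generated over $\Qb$ by the coefficients of $F'$ and $G$ and the coordinates of $x^{(0)},\ldots,x^{(\mu)}$. As $G$ lies on a variety of dimension $n$,
\begin{equation}\label{trdeg}
\operatorname{tr.deg}(E/\Qb)\leq\big(a-N(\mu+1)\big)+n+N(\mu+1)=a+n .
\end{equation}
Let $\tilde u$ be the $N$-tuple of polynomials of degree at most $\mu$ in one variable defined by
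\[
\tilde u(t_j)=-(F'+G)(x^{(j)})\qquad(0\leq j\leq\mu).
\]
Its coefficients belong to $E$, and Lagrange's formula gives
\[
u(Z)-\tilde u(Z)=\sum_{j=0}^{\mu}(F+G)(x^{(j)})\prod_{k\neq j}\frac{Z-t_k}{t_j-t_k}.
\]
Each product has $\mu$ factors. By (\ref{small}), all the coefficients of $u-\tilde u$ therefore have absolute value less than $1$. Those of $u$ have absolute value $1$, so each is equivalent to the corresponding coefficient of $\tilde u$.

Replace the coefficients of $u$ in (\ref{tuple}) by those of $\tilde u$. By Lemma \ref{free} we obtain $a+\mu=a+n+1$ algebraically independent elements of $E$. This contradicts (\ref{trdeg}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
Since $n<\dim\FF^N$, some non-zero polynomial $\Psi$ vanishes on $V$. We require $\Psi(-F)\neq0$ on $U$. The polynomial $1-\Psi(w-F)/\Psi(-F)$ then vanishes at $w=0$ and takes the value $1$ at each $g\in F+V$. Hence (a) follows from (\ref{triangle}).

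For (b), let $m$ be as in Lemma \ref{valuation}. Consider the irreducible variety
\[
Z=\{(F,G,x^{(1)},\ldots,x^{(m)})\in\FF^N\times V\times(\mathbb{A}^N)^m\mid t_j\neq t_k\text{ for }j\neq k\},
\]
where $t_j=t(x^{(j)})$. Let $x$ be the tuple of all the coordinates of the $x^{(i)}$, and let $w$ be the tuple of the regular functions
\[
\frac{(F_l+G_l)(x^{(i)})}{(t_j-t_k)^\mu}\qquad(1\leq l\leq N,\quad 1\leq i,j,k\leq m,\quad j\neq k)
\]
on $Z$. If the entries of $w$ generated a proper ideal of the ring $\Qb(F)[x,w]$, then Theorem A, applied in the function field of $Z$, would produce the data excluded by Lemma \ref{valuation}. So they generate the unit ideal. Clearing denominators, we obtain an identity of regular functions on $Z$,
\[
D(F)=\Theta(F,x,w),
\]
where $D\neq0$ and $\Theta$ are polynomials over $\Qb$ and $\Theta(F,x,0)=0$. We require $D(F)\neq0$ on $U$.

Fix such an $F\in\FF^N(\Qb)$. By (\ref{triangle}), applied to $\Theta/D(F)$, there is a system of constants such that $|w|_v\geq1/c_v$ at every point of $Z(\Qb)$ above $F$ with $|x|_v\leq1$. It follows that
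\begin{equation}\label{loj}
\min_{j\neq k}|t(x^{(j)})-t(x^{(k)})|_v^{\,\mu}\leq c_v\max_i|g(x^{(i)})|_v
\end{equation}
for all $g\in F+V(\Qb)$ and all $x^{(1)},\ldots,x^{(m)}\in\Qb^N$ with $|x^{(i)}|_v\leq1$. The same argument applies to each of the $N+1$ standard affine charts and each coordinate $t$ of that chart. We intersect the resulting open sets and take the largest values of $m$ and $c_v$.

Put $\epsilon_v=2$ if $v$ is archimedean and $\epsilon_v=1$ otherwise. If $\lambda=0$, a single part suffices, because $\delta_v\geq-\log\epsilon_v$. Let $\lambda>0$ and put $\rho=(c_ve^{-\lambda})^{1/\mu}$. Assign each point $P$ with $\lambda_v(g,P)\geq\lambda$ to a chart in which its affine coordinates have absolute value at most $1$. In that chart the value of $g$ at $P$ has absolute value at most $e^{-\lambda}$.

By (\ref{loj}), a given coordinate cannot take, on the points assigned to a given chart, $m$ values with mutual distances greater than $\rho$. Its values are therefore covered by fewer than $m$ closed discs of radius $\rho$. In this way our set is divided into at most $M=(N+1)m^N$ parts, in each of which corresponding coordinates differ by at most $\epsilon_v\rho$. The identity
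\[
x_iy_j-x_jy_i=x_i(y_j-x_j)-x_j(y_i-x_i)
\]
gives $\delta_v(P,Q)\geq-\log(\epsilon_v^2\rho)$ within a part. This proves (b), with $\epsilon_v^2c_v$ in place of $c_v$.
\end{proof}

From now on we fix $F\in U(\Qb)$ and a system of constants as in Proposition \ref{local}, and we put $\kappa=\sum_p\log c_p$. We let $K$, $S$ and $f=[f_0:\cdots:f_N]$ be as in Theorem \ref{T1}, and we put $g=(f_1,\ldots,f_N)\in F+V$. We also write $f$ for the tuple $(f_0,\ldots,f_N)$. No constant below depends on $K$, $S$ or $f$.

We call a point $P\in\PP^N(K)$ \emph{slow} if $h^+(f(P))<\frac32h^+(P)$.

\begin{prop}\label{slow}
For every $\Lambda\geq1$ there is a constant $C=C(V,F,\Lambda)$ such that, for every $T>0$, at most $C^s$ slow points satisfy $T\leq h^+(P)\leq\Lambda T$.
\end{prop}
\begin{proof}
Put $B_0=1+8\mu\kappa$. We first count all the points of $\PP^N(K)$ of height at most $B_0$. By compactness, $\PP^N(\mathbb{C})$ can be divided into a finite number $M_0$ of parts, in each of which the logarithmic distance is greater than $2B_0$. Choose an embedding $K\to\mathbb{C}$ for each archimedean place. The weights of these places add up to $1$. So, by (\ref{liouville}) applied to the set of archimedean places, two distinct points of height at most $B_0$ cannot lie in the same part under every one of these embeddings. There are thus at most $M_0^s$ such points.

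The part of $[T,\Lambda T]$ above $B_0$ is covered by intervals
\begin{equation}\label{window}
\Big[B,\ \Big(1+\frac1{16\mu}\Big)B\Big],\qquad B\geq B_0,
\end{equation}
whose number is bounded in terms of $\Lambda$ and $\mu$. It is enough to count the slow points $P=[x]$ whose height lies in one of them.

For $v\notin S$, good reduction and Proposition \ref{local}(a) give
\[
|f(x)|_v=|f|_v|x|_v^d\geq|g|_v|x|_v^d\geq c_v^{-1}|x|_v^d .
\]
For $v\in S$ we have $|f(x)|_v\geq|g(x)|_v\geq e^{-\lambda_v(g,P)}|x|_v^d$. Taking logarithms and summing over all places, we find
\[
\sum_{v\in S}\omega_v\lambda_v(g,P)\geq d\,h(P)-h(f(P))-\kappa\geq\Big(2\mu+\frac12\Big)B-\kappa\geq\Big(2\mu+\frac38\Big)B .
\]
Put $\sigma=B/(8s)$, so that the last expression is $(16\mu+3)s\sigma$. Rounding each finite term of the sum down to a multiple of $\sigma$ loses less than $s\sigma$ in total. Hence there are integers $b_v\geq0$, for $v\in S$, with
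\[
\omega_v\lambda_v(g,P)\geq b_v\sigma,\qquad\sum_{v\in S}b_v=(16\mu+2)s .
\]
There are at most $2^{(16\mu+3)s}$ tuples $(b_v)$ with this sum.

Fix one tuple, and apply Proposition \ref{local}(b) at each $v\in S$ with $\lambda=b_v\sigma/\omega_v$. The points belonging to this tuple fall into at most $M^s$ classes. If a class contained two distinct points $P,Q$, then (\ref{liouville}) would give
\[
\Big(2+\frac1{4\mu}\Big)B-\kappa\leq\sum_{v\in S}\omega_v\delta_v(P,Q)\leq h(P)+h(Q)\leq\Big(2+\frac1{8\mu}\Big)B .
\]
This is impossible, because $B>8\mu\kappa$. So at most $(2^{16\mu+3}M)^s$ slow points have height in (\ref{window}).
\end{proof}

An orbit may have much smaller height than $f$, for example when it lies on a subvariety on which $G$ vanishes. To find the range of heights to which Proposition \ref{slow} should be applied, we look for the simplest map that has the same orbit.

For $\Sigma\subset\PP^N(K)$ define the vector space
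\[
W(\Sigma)=\{\varphi\in\FF^{N+1}(K)\mid\varphi(x)\wedge f(x)=0\text{ for all }[x]\in\Sigma\}.
\]
It contains $f$, so its dimension is between $1$ and $r$. The morphisms in $W(\Sigma)$, that is, the tuples with non-zero resultant, give exactly the endomorphisms of degree $d$ over $K$ that agree with $f$ on $\Sigma$. For $P\in\PP^N(K)$ we put
\[
\tau(P)=\min\{h^+(\varphi)\mid\varphi\text{ is a morphism in }W(O_f(P))\}.
\]
The minimum exists by Northcott's theorem.

\begin{prop}\label{count}
There is a constant $c=c(N,d)>0$ with the following property. For every $\Lambda\geq1$ there is an integer $C=C(V,F,\Lambda)$ such that, for every $T>0$, at most $C^s$ points $P\in\PP^N(K)$ satisfy
\[
\hh_f(P)\leq c\,\tau(P)\qquad\text{and}\qquad T\leq\tau(P)\leq\Lambda T .
\]
\end{prop}

We need two more lemmas.

\begin{lemma}\label{noether}
There is an integer $m_0=m_0(N,d)\geq1$ such that, for every $P$,
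\[
W(O_f(P))=W(\{P,f(P),\ldots,f^{m_0-1}(P)\}).
\]
\end{lemma}
\begin{proof}
Regard the coordinates of $x$ and the coefficients of $f$ and $\varphi$ as indeterminates over $\QQ$. By Hilbert's basis theorem, the ideal generated by the coordinates of all the vectors $\varphi(f^i(x))\wedge f^{i+1}(x)$, for $i\geq0$, is generated by those with $i<m_0$, for some $m_0$. Now specialize.
\end{proof}

\begin{lemma}\label{interpolation}
There is a constant $C_2=C_2(N,d)\geq1$ such that, if $T\geq1$ and $h^+\leq T$ on $\Sigma\cup f(\Sigma)$, then $W(\Sigma)$ contains a morphism $\varphi$ with $h^+(\varphi)\leq C_2T$.
\end{lemma}
\begin{proof}
The space $W(\Sigma)$ is defined by the linear equations $y_i\varphi_j(x)=y_j\varphi_i(x)$, where $[x]\in\Sigma$ and $[y]=f([x])$. The coefficient vector of each non-trivial equation has projective height at most $(d+1)T$. Choose a maximal independent set of these equations; it has fewer than $r$ members. By Cramer's rule, $W(\Sigma)$ has a basis whose non-zero coordinates are, up to sign, maximal minors of the matrix of this system.

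The resultant is a polynomial of degree $R=(N+1)d^N$ on $W(\Sigma)$, and it does not vanish at $f$. So it is non-zero at some linear combination $\varphi$ of the basis vectors with coefficients in $\{0,1,\ldots,R\}$. Estimating the minors at each place gives
\[
h(\varphi)\leq r(d+1)T+\log(rR\cdot r!).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{count}]
The two lemmas give
\begin{equation}\label{tauup}
\tau(P)\leq C_2\max_{0\leq i\leq m_0}h^+(f^i(P)).
\end{equation}
If $\varphi$ is a morphism in $W(O_f(P))$, then $\hh_\varphi=\hh_f$ on $O_f(P)$. Applying Theorem B to such a $\varphi$ of least height, we get
\begin{equation}\label{taulow}
h^+(f^i(P))\leq d^{\,i}\hh_f(P)+C_1\tau(P)\qquad(i\geq0).
\end{equation}

Choose an integer $\ell$ with $(3/2)^\ell>C_2(C_1+1)$, and put $c=d^{-m_0-\ell}$. Let $P$ be as in the statement. By (\ref{taulow}),
\begin{equation}\label{ceiling}
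h^+(f^i(P))\leq(C_1+1)\tau(P)\qquad(0\leq i\leq m_0+\ell).
\end{equation}
By (\ref{tauup}) there is an $i\leq m_0$ with $h^+(f^i(P))\geq\tau(P)/C_2$. One of the points $f^i(P),\ldots,f^{i+\ell-1}(P)$ must be slow, since otherwise $f^{i+\ell}(P)$ would violate (\ref{ceiling}). Let $Q$ be the first slow point among them. The values of $h^+$ increase from $f^i(P)$ to $Q$, so
\[
T/C_2\leq h^+(Q)\leq(C_1+1)\Lambda T .
\]
By Proposition \ref{slow} there are at most $C^s$ possibilities for $Q$, with $C=C(V,F,\Lambda)$. Finally, $P$ is a preimage of $Q$ under $f^j$ for some $j<m_0+\ell$, and a fibre of $f^j$ has at most $d^{Nj}$ points. The proposition follows on enlarging $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $\Sigma$ be the set of preperiodic points in $\PP^N(K)$, which is finite by Northcott's theorem. For $T\geq1$ let $\Sigma_T=\{P\in\Sigma\mid\tau(P)\leq T\}$. Since $\tau(f(P))\leq\tau(P)$, we have $f(\Sigma_T)\subset\Sigma_T$. By (\ref{taulow}) we have $h^+\leq C_1T$ on $\Sigma_T$. Hence, by Lemma \ref{interpolation}, $W(\Sigma_T)$ contains a morphism $\varphi$ with $h^+(\varphi)\leq C_1C_2T$.

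Suppose that $P\in\Sigma$ satisfies $W(\Sigma_{\tau(P)})=W(\Sigma_T)$. The orbit of $P$ is contained in $\Sigma_{\tau(P)}$, so $\varphi\in W(O_f(P))$, and therefore
\begin{equation}\label{scales}
\tau(P)\leq C_1C_2T .
\end{equation}

The spaces $W(\Sigma_T)$ are non-zero and form a chain, so there are at most $r$ of them. Divide $\Sigma$ into at most $r$ groups according to the space $W(\Sigma_{\tau(P)})$. If $T$ is the least value of $\tau$ on a group, then by (\ref{scales}) all its values on that group lie in $[T,C_1C_2T]$. Since $\hh_f$ vanishes on $\Sigma$, Proposition \ref{count} with $\Lambda=C_1C_2$ gives $\#\Sigma\leq rC^s\leq(rC)^s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $c$ and $C$ be as in Proposition \ref{count} with $\Lambda=1$.

Suppose that $O_f(P)$ is Zariski dense. For $\varphi\in W(O_f(P))$ the forms $\varphi_if_j-\varphi_jf_i$ vanish identically. As the $f_i$ have no common factor, $\varphi$ is a scalar multiple of $f$. Thus $\tau(P)=h^+(f)$. The points $f^j(P)$ are distinct and also have dense orbits, so $\tau$ takes this value at each of them. By Proposition \ref{count}, some $j\leq C^s$ satisfies
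\[
d^{\,j}\hh_f(P)=\hh_f(f^j(P))>c\,h^+(f).
\]

Now suppose only that $O_f(P)$ is infinite. The spaces $W(O_f(f^j(P)))$ increase with $j$, so $\tau$ takes at most $r$ values on $O_f(P)$. By Proposition \ref{count}, some $j\leq rC^s$ satisfies
\[
d^{\,j}\hh_f(P)>c\,\tau(f^j(P))\geq c .
\]
Both assertions follow on enlarging $C$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
Homogenize in degree $d$, replace $V$ by its closure, and take $f=[X_0^d:F+G]$. We shrink $U$ so that the $N$ leading forms of $F$ have non-zero resultant. These are also the leading forms of $F+G$, so $f$ is a morphism of type $(V,F)$. It has good reduction at every $v\notin S$ at which $F$ has integral coefficients and this resultant is a unit.

The remaining places outside $S$ lie above a finite set of rational primes which depends only on $F$. If there are $q$ such primes, the number of these places is at most $q[K:\QQ]\leq2qs$. We add them to $S$, apply Theorems \ref{T1} and \ref{T2}, and replace $C$ by $C^{2q+1}$.
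\end{proof}

\end{document}
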